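\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\AdS}{\mathrm{AdS}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\gb}{\mathbf{g}}
\newcommand{\dv}{\,d\mathbf{v}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\bY}{\overline{Y}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
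\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\supp}{supp}

\title[Wick rotation of Lorentzian quasi-Fuchsian manifolds]{Wick rotation and the trace formula for\\ Lorentzian quasi-Fuchsian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Lorentzian quasi-Fuchsian manifold $M$ is an incomplete globally hyperbolic spacetime modelled on $\AdS_{n+1}$. For $n=2$, Delarue, Guillarmou and Monclair used the spacelike geodesic flow to construct a meromorphic resolvent of its wave operator. We prove, in every dimension, that this resolvent is the analytic continuation of the $L^2$ resolvent of an elliptic operator, namely the Laplacian of a complex-valued asymptotically hyperbolic metric obtained from $M$ by a global Wick rotation. Three results follow. The resolvent satisfies an exact Selberg trace formula. For every real spectral parameter above the critical exponent, it is the Feynman propagator of a canonical pure Hadamard state. Finally, a meromorphic resolvent exists on every smooth globally hyperbolic spacetime, of arbitrary curvature, that is quasi-Fuchsian near its initial and final singularities.
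\end{abstract}

\maketitle

\section{Introduction}

A quasi-Fuchsian subgroup $\Gamma\subset\SO(n,2)_\circ$ acts properly on a convex domain $\Omega$ of the anti-de Sitter space $\AdS_{n+1}$. The quotient $M=\Gamma\backslash\Omega$ is a globally hyperbolic spacetime with compact Cauchy hypersurfaces, which begins and ends in a singularity \cite{Me,BM,Ba}. It is neither complete nor stationary, and the boundary of $\Omega$ is in general very rough. The usual ways of attaching a spectrum to the wave operator $\Box_g$ therefore do not apply. For $n=2$, Delarue, Guillarmou and Monclair \cite{DGM} nevertheless proved that the sum over $\Gamma$ of a fundamental solution of $\Box_g+s(s-2)$ continues meromorphically to $s\in\C$, with poles of finite rank. They deduced this from the theory of Ruelle resonances, which does not say what spectral problem the sum solves. They asked whether there is a good one, observed that it ought to involve some boundary condition, and suggested that a Selberg trace formula should hold.

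For a convex co-compact Riemannian hyperbolic manifold, such questions are answered by elliptic theory. The sum over the group is the $L^2$ resolvent of the Laplacian. It continues meromorphically for all metrics of constant curvature near infinity \cite{MM,GZ}, and its regularized trace is the logarithmic derivative of the Selberg zeta function \cite{PP,BO}.

We show that the Lorentzian resolvent is also governed by an elliptic operator. More precisely, for all $n\geq2$:
\begin{enumerate}[leftmargin=*]
\item[(I)] Following the normal geodesics of a convex Cauchy hypersurface for all imaginary time produces an asymptotically hyperbolic manifold with a complex metric. Its Laplacian is elliptic, and its scattering resonances are those of $\Box_g$.
\item[(II)] The trace of the resolvent, taken over imaginary time, satisfies a Selberg trace formula.
\item[(III)] The resolvent defines a vacuum state on $M$, which depends only on $\Gamma$ and the spectral parameter.
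\item[(IV)] The resolvent is characterized by boundary conditions at the two singularities. These conditions also define resonances in variable curvature.
\end{enumerate}
The proofs make no use of the geodesic flow.

\subsection{Main results}
Let $q(x)=-x_1^2-x_2^2+x_3^2+\dots+x_{n+2}^2$ and $\AdS_{n+1}=\{q=-1\}$. We write
\[\zeta(z,z'):=-q(z,z'),\qquad z,z'\in\C^{n+2},\]
for the complex bilinear extension of $-q$. Fix a quasi-Fuchsian group $\Gamma$ (Definition \ref{def:QF}), and let $\delta_\Gamma$ be the exponent of convergence of $\sum_\gamma\|\gamma\|^{-s}$. Our sign convention is $\Box_g=-\Div\nabla$.

Let $G_s(\cosh d)$ be the kernel of $(\Delta+s(s-n))^{-1}$ on $\HH^{n+1}$. On $\Omega$, the operator $\Box_g+s(s-n)$ has a unique fundamental solution $F_s(x,x')$ that equals $iG_s(\zeta(x,x')+i0)$ off the diagonal (Proposition \ref{prop:link}). For $\Re s>\delta_\Gamma$ put
\begin{equation}\label{eq:Rbox}
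R_\Box(s;x,x'):=\sum_{\gamma\in\Gamma}F_s(x,\gamma x').
\end{equation}
When $n=2$ this is the resolvent $R_{\Box_g}(\lambda)$ of \cite{DGM}, with $\lambda=s-2$. We call a family of operators \emph{finitely meromorphic} if it is meromorphic and its polar parts have finite rank. The \emph{multiplicity} of a pole $s_0\neq n/2$ of a resolvent $R(s)$ is the rank of $\Res_{s_0}\big((2s-n)R(s)\big)$.

\subsubsection{The Wick rotation}
Choose a real analytic spacelike Cauchy hypersurface $\Sigma\subset M$ with induced metric $h$ and positive definite shape operator $B$ (Lemma \ref{lem:convex}). Near $\Sigma$ one has $g=-dt^2+h((\cos t+B\sin t)^2\cdot,\cdot)$. The substitution $t=-ir$ gives a complex metric and a complex volume density on all of $Y:=\R_r\times\Sigma$:
\begin{equation}\label{eq:gb}
\gb=dr^2+h\big((\cosh r-iB\sinh r)^2\cdot,\cdot\big),\qquad d\mathbf v=\det(\cosh r-iB\sinh r)\,dr\,dv_h .
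\end{equation}
Let $\Delta_Y$ be the Laplacian of $\gb$. Sobolev spaces on $Y$ refer to the Riemannian metric $g_0=dr^2+\cosh^2(r)\,h$. The two halves $Y^\pm=\{\pm r>0\}$ have Calder\'on projectors $\pi^\pm(s)$, which act on Cauchy data on $\Sigma$. For large $\Re s$, they project onto the data of the $L^2$ solutions of $(\Delta_Y+s(s-n))u=0$ in $Y^\pm$.

For the operator $\Box_g+s(s-n)$ on $M$, we denote by $E_\ret$ and $E_\adv$ the retarded and advanced inverses, and we put $E=E_\ret-E_\adv$. We write $\varrho u=(u,\partial_tu)|_\Sigma$, and $U_sf$ for the solution with Cauchy data $f$.

\begin{introthm}\label{thm:wick}
The operator $\Delta_Y$ is elliptic, and the following hold.
\begin{enumerate}[leftmargin=*]
\item For $\Re s>\max(n/2,\delta_\Gamma)$, the operator $\Delta_Y+s(s-n):H^2(Y)\to L^2(Y)$ is invertible. Its inverse $R_Y(s):C_c^\infty(Y)\to C^\infty(Y)$ has a finitely meromorphic continuation to $\C$.
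\item The family $R_\Box(s):C_c^\infty(M)\to\mc D'(M)$ has a finitely meromorphic continuation to $\C$, given by
\begin{equation}\label{eq:main}
R_\Box(s)=E_\adv+U_s\,\pi^+(s)\,\varrho E .
\end{equation}
\item The families $R_\Box$ and $R_Y$ have the same poles, with the same orders and multiplicities. Near $\Sigma\times\Sigma$, the polar part of $-iR_\Box$ is the analytic continuation, under $t=-ir$, of the polar part of $R_Y$.
\end{enumerate}
\end{introthm}

We call these poles the \emph{resonances} of $M$. For $n=2$ one has $\delta_\Gamma\leq1$ by \cite{GM}. The spectrum of $\Delta_Y$ is then contained in $[1,\infty)$, although its principal symbol is not real.

\subsubsection{The trace formula}
An element $\gamma\in\Gamma\setminus\{1\}$ translates a spacelike geodesic by a length $\ell(\gamma)$, with transverse holonomy $m_\gamma\in\SO(n-1,1)$. Let $\ell_0(\gamma)$ be the length of the underlying primitive element. The Selberg zeta function is
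\[Z_\Gamma(s)=\exp\Big(-\sum_{[\gamma]\neq1}\frac{\ell_0(\gamma)}{\ell(\gamma)}\,\frac{e^{-s\ell(\gamma)}}{\det(1-e^{-\ell(\gamma)}m_\gamma)}\Big),\]
where the sum is over conjugacy classes. For $n=2$, the group is given by two hyperbolic metrics on $\Sigma$, with length functions $L_1,L_2$, and
\[Z_\Gamma(s)=\prod_{[\gamma]\text{ primitive}}\ \prod_{k,l\geq0}\big(1-e^{-(s/2+k)L_1(\gamma)-(s/2+l)L_2(\gamma)}\big).\]
Removing the term $\gamma=1$ from \eqref{eq:Rbox} and restricting to the diagonal leaves $i\Theta_s(x)$, where
\[\Theta_s(x):=\sum_{\gamma\neq1}G_s(\zeta(x,\gamma x)).\]
This function continues analytically from $M$ to $Y$, by the same formula.

\begin{introthm}\label{thm:trace}
For $\Re s>\max(n/2,\delta_\Gamma)$ one has, with absolute convergence,
\begin{equation}\label{eq:trace}
(2s-n)\int_Y\Theta_s\dv=\sum_{[\gamma]\neq1}\frac{\ell_0(\gamma)\,e^{-s\ell(\gamma)}}{\det(1-e^{-\ell(\gamma)}m_\gamma)}=\frac{Z_\Gamma'(s)}{Z_\Gamma(s)} .
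\end{equation}
The finite part of the integral continues this function meromorphically to $\C$. Outside $n/2-\N_0$ its poles are simple, they are exactly the resonances of $M$, and the residue at each of them is its multiplicity.
\end{introthm}

\subsubsection{The vacuum state}
Define the bisolution $W_\Gamma^+(s)$ by $R_\Box(s)=E_\adv+iW^+_\Gamma(s)$. It is the sum over $\Gamma$ of the two-point function of anti-de Sitter space. Since $\Gamma$ is not amenable, there is no general reason for such a sum to be of positive type.

\begin{introthm}\label{thm:state}
For every real $s>\delta_\Gamma$, the distribution $W^+_\Gamma(s)$ is the two-point function of a pure quasi-free Hadamard state for $\Box_g+s(s-n)$ on $M$. Its Feynman propagator is $R_\Box(s)$.
\end{introthm}

For $n=2$ the interval cannot be enlarged, because $s=\delta_\Gamma$ is a pole \cite{DGM}.

\subsubsection{Resonances in variable curvature}
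We say that a solution on $M$ has \emph{positive}, respectively \emph{negative}, \emph{frequency} if its Cauchy data lie in the range of $\pi^+(s)$, respectively $\pi^-(s)$. By \eqref{eq:main}, this does not depend on $\Sigma$.

Let $(X,g)$ be a smooth globally hyperbolic spacetime. We say that it has \emph{quasi-Fuchsian ends} if there are quasi-Fuchsian manifolds $M_\inn$ and $M_\out$ with the following property. The past of some Cauchy hypersurface of $X$ is isometric to the past of a Cauchy hypersurface of $M_\inn$, and the future of some Cauchy hypersurface of $X$ is isometric to the future of one of $M_\out$. Both isometries preserve the time orientation. The manifolds $M_\inn$ and $M_\out$ may be different, and the metric is arbitrary between the ends. A solution on $X$ determines solutions on $M_\inn$ and $M_\out$, so we can speak of its frequency in the past and in the future.

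\begin{introthm}\label{thm:var}
Let $X$ have quasi-Fuchsian ends. There is a unique finitely meromorphic family $R_X(s):C_c^\infty(X)\to\mc D'(X)$, $s\in\C$, with the following property. For $s$ outside a discrete set, $u=R_X(s)\psi$ solves $(\Box_g+s(s-n))u=\psi$, the solution $u-E_\adv\psi$ has positive frequency in the future, and the solution $u-E_\ret\psi$ has negative frequency in the past.

If $s$ is real and larger than the critical exponents of both ends, then $s$ is not a pole and $R_X(s)$ is a Feynman inverse in the sense of Duistermaat and H\"ormander. If $X=M$, then $R_X=R_\Box$.
\end{introthm}

\subsection{Further previous results, comments and open questions}
The closest earlier work is \cite{DGM}, which contains the meromorphic continuation of $R_\Box$ for $n=2$. Flow resolvents, zeta functions and Poincar\'e series of more general Anosov groups are continued by dynamical methods in \cite{PS,DMS,GLW}. The Lorentzian trace formula of \cite{SZ} concerns stationary spacetimes.

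For a Fuchsian group and a totally geodesic $\Sigma$, the metric \eqref{eq:gb} is the real hyperbolic metric $dr^2+\cosh^2(r)h$. This case is well known in physics \cite{MaMa}. Complex metrics induced by immersions into the complex quadric were studied by Bonsante and El Emam \cite{BE}. Kontsevich and Segal \cite{KS} proposed complex metrics as a framework for Wick rotation; we need only ellipticity, which is weaker than their allowability condition. The Wick rotations of Benedetti and Bonsante \cite{BB} are of another kind, since they produce real metrics and change the holonomy. The complex tubes in Section \ref{sec:lorentz} are those of Bros, Epstein and Moschella \cite{BEM}.

The construction of Hadamard states from Calder\'on projectors is due to G\'erard and to G\'erard and Wrochna \cite{Ge,GW}. The Wick rotation in \cite{GW} is local, with a Dirichlet condition at small imaginary time, and the state depends on these choices. Our parametrix follows the scheme of \cite{MM,GZ}, and the role of evenness at the points $n/2-\N$ was identified in \cite{Gu}. Boundary conditions of the type used in Theorem \ref{thm:var} appear in \cite{BS,DS}. We take from \cite{DS} the idea that positivity makes the two frequency spaces complementary.

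The main new ingredient is Proposition \ref{prop:sector}. It says that convexity keeps any two points of the rotated manifold uniformly away from being causally related, so that the hyperbolic Green function is defined on the whole of it. The other new steps are the evaluation of the orbital integrals on a contour that has no continuous symmetry, and the propagation of positivity down to $\delta_\Gamma$.

We do not compute the residues of \eqref{eq:trace} on $n/2-\N_0$, where topological terms are expected as in \cite{PP,BO}. Nor do we construct a self-adjoint extension of $\Box_g$ in $L^2(M)$: the spectral problem found here is posed on $Y$. It would be interesting to have a Wick rotation in higher signature.

\subsection{Structure of the paper}
Section \ref{sec:geom} constructs the Wick rotation. Section \ref{sec:res} studies the resolvent of $\Delta_Y$, and Section \ref{sec:trace} proves the trace formula on $Y$. In Section \ref{sec:lorentz} we return to $M$ and complete the proofs of Theorems \ref{thm:wick} and \ref{thm:trace}. Theorems \ref{thm:state} and \ref{thm:var} are proved in Sections \ref{sec:state} and \ref{sec:var}.

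\section{Geometry of the Wick rotation}\label{sec:geom}

We first recall what is needed about quasi-Fuchsian groups, and then prove the estimate on which the rest of the paper depends. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $A\asymp A'$ when $A/A'$ lies between two positive constants.

\subsection{Quasi-Fuchsian groups}
The boundary $\partial\AdS_{n+1}$ is the set of null rays $[\xi]$. A subset is \emph{acausal} if $\zeta(\xi,\xi')>0$ for any two distinct points of it.

\begin{definition}\label{def:QF}
A torsion-free discrete subgroup $\Gamma\subset\SO(n,2)_\circ$ is \emph{quasi-Fuchsian} if it preserves an acausal topological $(n-1)$-sphere $\Lambda\subset\partial\AdS_{n+1}$ and acts properly and co-compactly on the convex hull $C(\Lambda)\subset\AdS_{n+1}$.
\end{definition}

Put $\widehat\Omega=\{x\in\R^{n+2}\,|\,\zeta(x,\xi)>0\ \text{for all }[\xi]\in\Lambda\}$ and $\Omega=\widehat\Omega\cap\AdS_{n+1}$. We use the following standard facts; see \cite{Me,BM,Ba,DGK,MST}.
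\begin{enumerate}[label=(Q\arabic*),leftmargin=*]
\item\label{Q1} The convex cone $\widehat\Omega$ is open and contained in $\{q<0\}$, and $C(\Lambda)\subset\Omega$. The action of $\Gamma$ on $\Omega$ is free and proper, and $M=\Gamma\backslash\Omega$ is globally hyperbolic with compact Cauchy hypersurfaces. For a non-empty compact $K\subset\Omega$, the accumulation set of $\Gamma K$ at infinity is $\Lambda$.
\item\label{Q2} Each $\gamma\neq1$ has cyclic centralizer and exactly two fixed points $[\xi_\pm]$ in $\Lambda$. One has $\gamma\xi_\pm=e^{\pm\ell(\gamma)}\xi_\pm$, and the restriction $m_\gamma$ of $\gamma$ to $\{\xi_+,\xi_-\}^\perp$ has spectral radius less than $e^{\ell(\gamma)}$.
\item\label{Q3} A complete connected immersed spacelike hypersurface of $\AdS_{n+1}$ is embedded, and $\zeta(x,x')>1$ for any two distinct points of it.
\end{enumerate}
By \ref{Q1}, $q(x+x')<0$ for $x,x'\in\Omega$. Thus $\zeta>-1$ on $\Omega\times\Omega$, and any two points are joined by a geodesic in $\Omega$. They are causally related if and only if $\zeta\leq1$, and their Lorentzian distance is then $\arccos\zeta<\pi$. For fixed $p$ with $q(p)=-1$, the function $\zeta=\zeta(\cdot,p)$ satisfies
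\begin{equation}\label{eq:zeta}
g(\nabla\zeta,\nabla\zeta)=\zeta^2-1,\qquad\Hess\zeta=\zeta\,g .
\end{equation}

\begin{lemma}\label{lem:growth}
For each compact $K\subset\Omega$ there are $c,C>0$ such that $c\|\gamma\|-C\leq\zeta(x,\gamma x')\leq C\|\gamma\|$ for all $x,x'\in K$ and $\gamma\in\Gamma$.
\end{lemma}
\begin{proof}
The upper bound is clear. Choose $\eps>0$ so that the closed $\eps$-neighbourhood $K'$ of $K$ in $\R^{n+2}$ lies in $\widehat\Omega$. As $\zeta>-1$ on $\Omega\times\Omega$, homogeneity gives $\zeta(y,\gamma y')\geq-C$ for $y,y'\in K'$. Averaging over the two pairs $(y,y')=(x\pm\eps u,x'\pm\eps u')$, with $|u|=|u'|=1$, we get $\zeta(x,\gamma x')+\eps^2\zeta(u,\gamma u')\geq-C$. Now choose $u,u'$ with $\zeta(u,\gamma u')=-\|\gamma\|$.
\end{proof}

\subsection{Convex Cauchy hypersurfaces}
Let $\nu$ be the future unit normal of a spacelike hypersurface, viewed as a map to $\AdS_{n+1}$. The shape operator is defined by $d\nu=B$, and the hypersurface is \emph{strongly convex} if $B>0$. Convex Cauchy hypersurfaces are a familiar tool \cite{Ba,MST}. We include a short construction with the regularity we need.

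\begin{lemma}\label{lem:convex}
$M$ has a real analytic, strongly convex, spacelike Cauchy hypersurface.
\end{lemma}
\begin{proof}
Take a Cauchy hypersurface that has the compact set $\Gamma\backslash C(\Lambda)$ in its chronological future, and let $S_0\subset\Omega$ be its lift. A point $x\in S_0$ is not in $C(\Lambda)$, so the bipolar theorem gives $y\in\Omega$ with $\zeta(x,y)<0$. This means that $y$ is timelike related to $x$, at distance greater than $\pi/2$. By the reverse triangle inequality, $x$ cannot have such points both in its future and in its past. As $S_0$ is connected, the same alternative holds for all $x\in S_0$. It is the future: if $x$ lies in the past of $x'\in C(\Lambda)$, a point $y$ in the past of $x$ would satisfy $\zeta(x',y)<0$, whereas $\zeta>0$ on $C(\Lambda)\times\Omega$. By co-compactness we can always take $y\in\Gamma A$, for a fixed finite set $A\subset\Omega$.

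Let $\phi$ be a smooth convex function with $\phi=0$ on $[0,\infty)$ and $\phi'<0$ on $(-\infty,0)$. Put
\[f(x)=\sum_{y\in\Gamma A\cap I^+(x)}\phi(\zeta(x,y)).\]
The sum is locally finite by Lemma \ref{lem:growth}, so $f$ is smooth and $\Gamma$-invariant. Where $f>0$, its differential is negative on future causal vectors. There, by \eqref{eq:zeta}, $\Hess f=\sum(\phi''d\zeta^2+\zeta\phi'g)$ is positive on spacelike vectors. Moreover $f$ vanishes in the future of any Cauchy hypersurface of $M$ that is later than the image of $A$. Hence, for $0<\eps<\min_{S_0}f$, every inextendible timelike curve meets $\{f=\eps\}$ exactly once. This level set is a smooth spacelike Cauchy hypersurface of $M$, and $h(B\cdot,\cdot)=\Hess f/|df(\nu)|>0$. Finally, approximate it in the $C^2$ topology by a real analytic hypersurface.
\end{proof}

Fix such a $\Sigma$, and let $S\subset\Omega$ be its lift. For $x,x'\in S$ with normals $\nu,\nu'$, define
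\[a=\zeta(x,x')-1,\qquad a^*=\zeta(\nu,\nu')-1,\qquad b=\zeta(x,\nu'),\qquad b^*=\zeta(\nu,x').\]

\begin{lemma}\label{lem:four}
One has $\nu(S)\subset\Omega$. For $x\neq x'$ the four numbers above are positive, and $a\asymp a^*\asymp b\asymp b^*$ uniformly.
\end{lemma}
\begin{proof}
Both $S$ and the immersion $\nu$, whose induced metric is $h(B\cdot,B\cdot)$, are spacelike and complete. So $a,a^*>0$ by \ref{Q3}. Let $x'$ move along a unit speed geodesic of $S$ issuing from $x$, and put $k=h(B\dot x',\dot x')>0$. Then $\ddot x'=x'+k\nu'$, and therefore
\[\ddot b^*=b^*+k(1+a^*),\qquad b^*(0)=\dot b^*(0)=0 .\]
This gives $b^*>0$, and $b>0$ follows by symmetry.

Apply this to the equidistant hypersurface at a small time $t>0$. It is again strongly convex, its normal is $\nu\cos t-x\sin t$, and it accumulates on all of $\Lambda$. Hence $\zeta(\nu,\xi)\geq\tan(t)\,\zeta(x,\xi)>0$ for $[\xi]\in\Lambda$, that is, $\nu\in\Omega$.

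To compare the four numbers, we may keep $x$ in a compact set $K$ with $\Gamma K=S$. If $x'=\exp_x(w)$ with $w\to0$, they are asymptotic to one half of $h(w,w)$, $h(Bw,Bw)$, $h(Bw,w)$ and $h(Bw,w)$. If $x'\in\gamma K$ with $\|\gamma\|$ large, all four are comparable to $\|\gamma\|$, by Lemma \ref{lem:growth} applied to $K\cup\nu(K)$. The remaining pairs form a compact set.
\end{proof}

\subsection{The rotated manifold}
Put $\tau=\tanh r$ and $\rho=1/\cosh r$, so that $\rho^2=1-\tau^2$. We compactify $Y$ as $\bY=[-1,1]_\tau\times\Sigma$. The smooth structure of $\bY$ is the one given by $\tau$, so $\rho^2$ is a boundary defining function. Let $\tY=\R\times S$, and consider the $\Gamma$-equivariant map
\[\iota:\tY\to\AdS^\C:=\{z\in\C^{n+2}\,|\,q(z)=-1\},\qquad\iota(r,x)=x\cosh r-i\nu(x)\sinh r .\]
Then $\iota^*q=\gb$. This form is non-degenerate, so $d\iota$ identifies $T\tY\otimes\C$ with the holomorphic tangent bundle of $\AdS^\C$. Gradients, divergences and Laplacians of holomorphic objects thus restrict to those of $\gb$. In particular \eqref{eq:zeta} holds on $\tY$ for every $p\in\AdS^\C$. We omit $\iota$ from the notation. For $y=(r,x)$ and $y'=(r',x')$ we find
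\begin{equation}\label{eq:Psi}
\zeta(y,y')=\cosh(r-r')+\frac{\Psi}{\rho\rho'},\qquad\Psi:=a-\tau\tau'a^*-i(\tau'b+\tau b^*).
\end{equation}

\begin{prop}\label{prop:sector}
There is $\eps>0$ such that, for all distinct $y,y'\in\tY$,
\[|\arg(\zeta(y,y')-1)|\leq\pi-\eps,\qquad|\zeta(y,y')-1|\asymp\cosh(r-r')-1+\frac{a}{\rho\rho'} .\]
The function $\Phi:=\rho\rho'\zeta=1-\tau\tau'+\Psi$ is smooth on $([-1,1]\times S)^2$, takes values in the same sector, and satisfies $|\Phi|\asymp1-\tau\tau'+a$.
\end{prop}
\begin{proof}
The case $x=x'$ is clear. Let $a,a^*,b,b^*$ be any positive numbers and let $|\tau|,|\tau'|\leq1$. If $\Im\Psi=0$, then $\tau\tau'\leq0$, and so $\Psi\geq a$. Thus $\Psi\notin(-\infty,0]$. By Lemma \ref{lem:four}, $\Psi/a$ stays in a compact subset of $\C\setminus(-\infty,0]$. Finally, if $|\arg w|\leq\pi-\eps$ and $c\geq0$, then $w+c$ lies in the same sector and $|w+c|\asymp|w|+c$.
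\end{proof}

\section{Resolvent of the Laplacian on the rotated manifold}\label{sec:res}

In this section we prove part (1) of Theorem \ref{thm:wick} and describe the kernel of $R_Y(s)$ near infinity. Put $\mu(s)=s(s-n)$ and $P_s=\Delta_Y+\mu(s)$. Kernels and transposes refer to the bilinear pairing $\int uv\dv$, for which $P_s$ is symmetric.

\subsection{Coercivity}
Let $j=\det(1-i\tau B)$, so that $d\mathbf v=j\,dv_{g_0}$. Let $\Delta_\tau$ be the Laplacian of $h((1-i\tau B)^2\cdot,\cdot)$ on $\Sigma$. Then
\begin{equation}\label{eq:Lap}
\Delta_Y=-\partial_r^2-(n\tau+\rho^2\partial_\tau\log j)\,\partial_r+\rho^2\Delta_\tau,\qquad\partial_r=\rho^2\partial_\tau .
\end{equation}
The metric $g_0$ has bounded geometry, and the coefficients of $\Delta_Y$ are bounded with all their covariant derivatives. Relative to $g_0$, the eigenvalues of $\gb^{-1}$ are $1$ and the numbers $(1-i\tau k_l)^{-2}$, where $0<k_l\leq k_{\max}$ are the eigenvalues of $B$. Put $\vartheta=-\arctan(\tau k_{\max})$. After multiplication by $e^{i\vartheta}$, all the eigenvalues have argument at most $\arctan k_{\max}<\pi/2$ in absolute value. Hence
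\begin{equation}\label{eq:ell}
\Re(e^{i\vartheta}\gb^{-1})\geq c\,g_0^{-1}.
\end{equation}
So $\Delta_Y$ is uniformly elliptic, and $\Delta_\tau$ is elliptic for all $\tau\in[-1,1]$.

\begin{lemma}\label{lem:coercive}
Fix $N\geq0$. For all large real $s$, the operator $P_s:\rho^NH^2\to\rho^NL^2$ is invertible, and every solution $u\in H^2(Y^\pm)$ of $P_su=0$ satisfies $\pm\Re\int_\Sigma\bar u\,\partial_ru\,dv_h\leq0$.
\end{lemma}
\begin{proof}
Integrate by parts, use \eqref{eq:ell}, and absorb the first order terms into $\mu(s)\cos\vartheta\,|u|^2$. Since $\vartheta=0$ and $j=1$ on $\Sigma$, we obtain for large $s$
\[\Re\int_{Y^\pm}e^{i\vartheta}\,\bar u\,P_su\,dv_{g_0}\geq c\|u\|^2_{H^1(Y^\pm)}\pm\Re\int_\Sigma\bar u\,\partial_ru\,dv_h .\]
This proves the second claim. On all of $Y$ there is no boundary term, and conjugation by $\rho^N$ only adds bounded lower order terms. The Lax--Milgram lemma and uniform elliptic regularity give the first claim.
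\end{proof}

\subsection{The resolvent as a sum over the group}
For $|\zeta|>1$ one has \cite{GZ}
\begin{equation}\label{eq:Gs}
G_s(\zeta)=\frac{2^{-s-1}}{\pi^{n/2}}\sum_{k\geq0}\frac{2^{-2k}\,\Gamma(s+2k)}{k!\,\Gamma(s-\frac n2+1+k)}\,\zeta^{-s-2k}=:\zeta^{-s}\widehat G_s(\zeta^{-2}).
\end{equation}
This function solves $(\zeta^2-1)G''+(n+1)\zeta G'=\mu(s)G$ and is holomorphic in $\zeta\in\C\setminus(-\infty,1]$. As $\zeta\to1$ one has $G_s'\sim-|\Sph^n|^{-1}(\zeta^2-1)^{-(n+1)/2}$, where $(\zeta^2-1)^\alpha$ means $(\zeta-1)^\alpha(\zeta+1)^\alpha$. For even $n$, $G_s$ is entire in $s$. For odd $n$ it has simple poles on $-\N_0$, and the residues are polynomials in $\zeta$.

\begin{lemma}\label{lem:flux}
Let $y'\in\tY$ and $\zeta=\zeta(\cdot,y')$. If $\phi(\zeta)\sim c(\zeta^2-1)^{-(n+1)/2}$ as $\zeta\to1$, then the outward flux of $\phi(\zeta)\nabla\zeta$ through small coordinate spheres about $y'$ tends to $c|\Sph^n|$.
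\end{lemma}
\begin{proof}
Choose coordinates centred at $y'$ in which $\gb(y')=\sum_{l=0}^n\lambda_l^2dy_l^2$, with $\lambda_0=1$ and $\lambda_l=1-i\tau'k_l$. Then $2(\zeta-1)=\sum\lambda_l^2y_l^2+O(|y|^3)$ and $\nabla\zeta=y+O(|y|^2)$. The flux therefore tends to
\[c\,\lambda_0\cdots\lambda_n\int_{\Sph^n}\Big(\sum\lambda_l^2\omega_l^2\Big)^{-(n+1)/2}d\omega .\]
This expression is holomorphic in $\lambda$ on the connected open set where $\Re\lambda_l>0$ and $|\arg\lambda_l-\arg\lambda_m|<\pi/2$ for all $l,m$. For positive $\lambda_l$ it equals $c|\Sph^n|$.
\end{proof}

\begin{prop}\label{prop:series}
For $\Re s>\delta_\Gamma$, the series
\begin{equation}\label{eq:RY}
R_Y(s;y,y'):=\sum_{\gamma\in\Gamma}G_s(\zeta(y,\gamma y'))
\end{equation}
defines a symmetric fundamental solution of $P_s$ on $Y$, holomorphic in $s$. For large real $s$ it is the kernel of the inverse of $P_s:H^2\to L^2$.
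\end{prop}
\begin{proof}
By Proposition \ref{prop:sector}, $G_s(\zeta(y,y'))$ is defined and smooth off the diagonal of $\tY\times\tY$, and it is locally integrable. By \eqref{eq:zeta} it is annihilated by $P_s$ off the diagonal. Green's formula and Lemma \ref{lem:flux} show that it is a fundamental solution. Now keep $x$ and $y'$ in compact sets. Proposition \ref{prop:sector} and Lemma \ref{lem:growth} give $|\zeta(y,\gamma y')|\asymp\|\gamma\|/\rho$. So the series converges together with its derivatives, and $R_Y(s)\psi=O(\rho^{\Re s})$ for $\psi\in C_c^\infty(Y)$. For large $s$ this function lies in $L^2$, hence in $H^2$, and Lemma \ref{lem:coercive} applies.
\end{proof}

\subsection{Meromorphic continuation}
Take a finite partition of unity $(\chi_i)$ on $\Sigma$, and cutoffs $\tilde\chi_i$ equal to $1$ near $\supp\chi_i$ and supported in small balls. Define
\[Q_0(s;y,y')=\sum_i\tilde\chi_i(x)\,G_s(\zeta(y,y'))\,\chi_i(x'),\]
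where the $i$-th term is computed in a lift of the $i$-th ball to $S$.

\begin{prop}\label{prop:mero}
The family $R_Y(s):L^2_{\rm comp}\to H^2_{\rm loc}$ continues finitely meromorphically to $\C$. Its kernel is $Q_0(s)+(\rho\rho')^sH_s$, where $H_s$ is meromorphic with values in $C^\infty(\bY\times\bY)$.
\end{prop}
\begin{proof}
\emph{Step 1: the first parametrix.} Identify each ball with a ball in $\HH^n$, and $\R\times\HH^n$ with $\HH^{n+1}$ by Fermi coordinates. The distance $d$ of $\HH^{n+1}$ is given by $\cosh d=\cosh(r-r')+(\cosh d_{\HH^n}-1)/(\rho\rho')$. By Proposition \ref{prop:sector}, $|\zeta-1|\asymp\cosh d-1$ on the support of each term of $Q_0$. Also $\rho\rho'\leq Ce^{-d}$ there. Suppose that $N\geq0$ and $\Re s+N>n/2$. Then each term of $(\rho\rho')^N|Q_0|$ is at most $CG_{\Re s+N}(\cosh d)$, which is the kernel of a bounded operator on $L^2(\HH^{n+1})$. Hence
\begin{equation}\label{eq:Q0}
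Q_0(s):\rho^NL^2\to\rho^{-N}L^2\quad\text{is finitely meromorphic in }\Re s>n/2-N .
\end{equation}
Here we used that a polynomial in $\zeta(y,y')$ is a kernel of finite rank. For $|\zeta|>1$ we have
\begin{equation}\label{eq:GPhi}
G_s(\zeta)=(\rho\rho')^s\,\Phi^{-s}\,\widehat G_s(\rho^2\rho'^2\Phi^{-2}).
\end{equation}
By \eqref{eq:Lap}, $P_sQ_0=1+K_0$ with $K_0=\sum_i\rho^2[\Delta_\tau,\tilde\chi_i]G_s\chi_i$. On the support of $K_0$ the function $a$ is bounded below, so $\Phi$ does not vanish. Thus $K_0\in\rho^{s+2}\rho'^sC^\infty(\bY\times\bY)$.

\emph{Step 2: improving the error.} Put $v=\rho^2$, $s_l=n/2-l$ and $\widetilde P_s=\rho^{-s-2}P_s\rho^s$. By \eqref{eq:Lap}, $\widetilde P_s$ has smooth coefficients on $\bY$. For $u=u(x)$ it satisfies
\[\widetilde P_s(v^lu)=-4l(s-s_l)v^{l-1}u+v^l(\Delta_\tau+\beta_{l,s})u,\]
where $\beta_{l,s}\in C^\infty(\bY)$ is polynomial in $s$. Let $k\in C^\infty(\bY)$ have Taylor series $\sum v^lk_l$ at $\partial\bY$. We look for $u$, equal to $\sum_{l<N}v^lu_l$ near $\partial\bY$, such that $\widetilde P_su-k\in v^{N-1}C^\infty(\bY)$. This means that
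\begin{equation}\label{eq:rec}
4l(s-s_l)u_l=\Delta_{\pm1}u_{l-1}+\sum_{m<l}T_{lm}(s)u_m-k_{l-1},\qquad1\leq l<N .
\end{equation}
Here the $T_{lm}$ are differential operators of order at most $2$, and $T_{l,l-1}$ has order $0$.

The coefficient $u_0$ is free. At $s=s_l$, after $u_1,\dots,u_{l-1}$ are eliminated, the right side of \eqref{eq:rec} becomes $\mc P_lu_0+\mc B_lk$. The operator $\mc B_l$ is continuous, and the principal part of $\mc P_l$ is a non-zero multiple of $\Delta_{\pm1}^l$. So $\mc P_l$ is elliptic on $\partial\bY$ and has a right inverse $\mc G_l$ modulo finite rank. By Lagrange interpolation, choose $u_0(s)$ polynomial in $s$ with $u_0(s_l)=-\mc G_l\mc B_lk$ for $1\leq l<N$. The residue of $k\mapsto u_l$ at $s_l$ then has finite rank, and it determines the residues of the later coefficients at $s_l$. We obtain a finitely meromorphic family $\mc S_N(s):k\mapsto u$ on $C^\infty(\bY)$. Put $Q_N=Q_0-\rho^s\mc S_N\rho^{-s-2}K_0$. Then
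\[P_sQ_N=1+K_N,\qquad K_N\in\rho^{s+2N}\rho'^sC^\infty(\bY^2),\qquad Q_N-Q_0\in(\rho\rho')^sC^\infty(\bY^2).\]

\emph{Step 3: inversion.} In $\Re s>n/2-N$, the family $Q_N$ satisfies \eqref{eq:Q0}, and $K_N$ is a finitely meromorphic family of Hilbert--Schmidt operators on $\rho^NL^2$. Fix a large real $s_*$ as in Lemma \ref{lem:coercive}, and put $Q(s)=Q_N(s)-P_{s_*}^{-1}K_N(s_*)$. Then $P_sQ(s)=1+K(s)$, where
\[K(s)=K_N(s)-K_N(s_*)-(\mu(s)-\mu(s_*))P_{s_*}^{-1}K_N(s_*)\]
is compact on $\rho^NL^2$ and vanishes at $s_*$. By the meromorphic Fredholm theorem \cite[Appendix C]{DZ}, $Q(s)(1+K(s))^{-1}:\rho^NL^2\to\rho^{-N}L^2$ is finitely meromorphic. For real $s$ near $s_*$ it is a right inverse of $P_s$ with values in $L^2$, so it equals $R_Y(s)$. Elliptic regularity now gives the first claim.

\emph{Step 4: the kernel.} For large real $s$ we have $R_Y=Q_N-R_YK_N$, and by transposition $R_Y=Q_N^t-K_N^tR_Y$. By continuation,
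\[R_Y=Q_N-Q_N^tK_N+K_N^tR_YK_N\qquad\text{in }\Re s>n/2-N .\]
The kernels of $Q_N-Q_0$, $(Q_N-Q_0)^tK_N$ and $K_N^tR_YK_N$ belong to $(\rho\rho')^sC^\infty(\bY^2)$. It remains to prove the following. Given $m$ and a compact set of values of $s$ free of poles, $Q_0^t$ maps $\rho^{s+2N}C^\infty(\bY)$ continuously into $\rho^sC^m(\bY)$ when $N$ is large.

Using a partition of unity in $r$, split $k\in\rho^{s+2N}C^\infty(\bY)$ into pieces $k^{(l)}$ supported where $\rho\asymp2^{-l}$. Put $w_l(y)=\int G_s(\zeta(y,y'))(\tilde\chi_ik^{(l)})(y')\dv(y')$. In what follows $\eps$ is small and the exponent $C$ does not depend on $N$. Where $\rho\leq\eps2^{-l}$, Proposition \ref{prop:sector} gives $|\zeta|\geq2$ and $|\Phi|\geq c\rho'^2$. By \eqref{eq:GPhi}, $\rho^{-s}w_l=O(2^{(C-2N)l})$ in $C^m(\bY)$ in that region. Where $\rho\geq\eps2^{-l-3}$, the kernel bound of Step 1 gives $w_l=O(2^{(C-2N)l})$. Interior estimates for $P_sw_l=\tilde\chi_ik^{(l)}$, on $g_0$-balls of fixed radius, give the same bound for the covariant derivatives of $w_l$ where $\rho\geq\eps2^{-l-1}$. Each derivative on $\bY$ costs at most a further factor $O(4^l)$. So $\sum_l\rho^{-s}\chi_iw_l$ converges in $C^m(\bY)$ for large $N$.
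\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wick}, part (1)]
By Proposition \ref{prop:series} there is no pole in $\Re s>\delta_\Gamma$. If also $\Re s>n/2$, then $Q_0$ is bounded on $L^2$ by \eqref{eq:Q0}, and $(\rho\rho')^sH_s$ is Hilbert--Schmidt. The identities $P_sR_Y=R_YP_s=1$ hold on $C_c^\infty(Y)$. They extend to $L^2$ and $H^2$ by density and elliptic regularity.
\end{proof}

\section{The trace formula}\label{sec:trace}

The centralizer of $\gamma$ in $\SO(n,2)$ does not preserve $\tY$, so the orbital integrals cannot be computed by separating variables. We keep the contour fixed and deform the integrand instead.

\subsection{Orbital integrals}
In this subsection $s$ is real and large. For $y=(r,x)\in\tY$ put $\langle y\rangle=|x|\cosh r$. If $x\in\gamma K$ for a fixed compact $K\subset S$, then $|x|\asymp\|\gamma\|$ by Lemma \ref{lem:growth}. Hence $\langle y\rangle^{-\sigma}$ is integrable on $\tY$ for $\sigma>\max(n,\delta_\Gamma)$. Moreover $\iota(y)$, and the images under $d\iota$ of $g_0$-unit vectors, are $O(\langle y\rangle)$. So a vector $V\in T_y\AdS^\C$ has $g_0$-norm $O(\langle y\rangle|V|)$. As $g_0$ is complete, a cutoff argument gives
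\begin{equation}\label{eq:stokes}
\int\Div V\dv=0\qquad\text{if }\ |V|+|\Div V|=O(\langle y\rangle^{-\sigma})\ \text{ with $\sigma$ large}.
\end{equation}
This holds on $\tY$. It also holds on the quotient of $\tY$ by a subgroup of $\Gamma$, if $V$ is invariant and the bound holds on a fundamental domain.

Let $\mc U=\{p\in\Omega\,|\,\zeta(x,p)>0\text{ for all }x\in S\}$. This set is convex and contains $S$ and $C(\Lambda)$. By Lemma \ref{lem:growth} it is open, and $\Re\zeta(y,p)\asymp\langle y\rangle$ locally uniformly in $p\in\mc U$.

\begin{lemma}\label{lem:radial}
For every $p\in\mc U$,
\[\int_{\tY}\zeta(y,p)^{-2s}\dv(y)=\int_\R(\cosh\eta)^{-2s}d\eta\int_{\R^n}(1+|w|^2)^{-s}dw .\]
\end{lemma}
\begin{proof}
The derivative of the left side along a Killing field $V$ is $-\int\Div(\zeta^{-2s}V)\dv$, which vanishes by \eqref{eq:stokes}. We may therefore take $p\in S\subset\tY$. Put
\[\phi(\zeta)=-(\zeta^2-1)^{-(n+1)/2}\int_\zeta^\infty v^{-2s}(v^2-1)^{(n-1)/2}dv,\qquad\zeta\in\C\setminus(-\infty,1].\]
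By Proposition \ref{prop:sector}, $\phi(\zeta)\nabla\zeta$ is smooth on $\tY\setminus\{p\}$, and by \eqref{eq:zeta} its divergence is $\zeta^{-2s}$. By \eqref{eq:stokes} and Lemma \ref{lem:flux}, the integral equals $|\Sph^n|\int_1^\infty v^{-2s}(v^2-1)^{(n-1)/2}dv=\int_{\HH^{n+1}}(\cosh d)^{-2s}$. In Fermi coordinates about a geodesic of $\HH^{n+1}$ one has $\cosh d=\sqrt{1+|w|^2}\cosh\eta$, and the volume is $d\eta\,dw$.
\end{proof}

\begin{prop}\label{prop:orbital}
Let $\gamma\neq1$ have centralizer $\Gamma_\gamma$, and write $\ell,\ell_0,m$ for $\ell(\gamma),\ell_0(\gamma),m_\gamma$. Then
\[\int_{\Gamma_\gamma\backslash\tY}G_s(\zeta(y,\gamma y))\dv=\frac{\ell_0\,e^{-s\ell}}{(2s-n)\det(1-e^{-\ell}m)} .\]
\end{prop}
\begin{proof}
\emph{Coordinates.} Normalize $\zeta(\xi_+,\xi_-)=2$. Write $z\in\AdS^\C$ as $z=\frac12(z_+\xi_++z_-\xi_-)+w$, with $z_\pm=\zeta(z,\xi_\mp)$ and $w\perp\xi_\pm$. Then
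\[z_+z_-=1+q(w),\qquad\zeta_\gamma(z):=\zeta(z,\gamma z)=\cosh\ell+\tfrac12q(w,Dw),\]
where $D=2\cosh\ell-m-m^{-1}=e^\ell(1-e^{-\ell}m)(1-e^{-\ell}m^{-1})$. The operator $D$ is $q$-symmetric. The eigenvalues of $m$ are real or of modulus one, so by \ref{Q2} those of $D$ are positive. Also $\sqrt{\det D}=e^{n\ell/2}\det(1-e^{-\ell}m)$.

The open set $\{\Re z_\pm>0\}$ contains $\tY$. On it, $w$ and $\eta=\frac12\log(z_+/z_-)$ are holomorphic coordinates, and the volume form is a constant multiple of $d\eta\wedge dw$. A generator of $\Gamma_\gamma$ acts by $(\eta,w)\mapsto(\eta+\ell_0,m_0w)$, where $m_0$ commutes with $D$.

\emph{Estimates.} The function $\zeta(\nu(x),\xi)/\zeta(x,\xi)$ on $S\times\Lambda$ is positive, continuous and $\Gamma$-invariant, hence bounded. So for $r\geq0$ the numbers $z_\pm$ have argument in $[-\pi/2+\eps,0]$. By \eqref{eq:Psi}, $\Im\zeta_\gamma\leq0$ there. Together with Proposition \ref{prop:sector}, this shows that for $r\geq0$ and $\theta\in[-1,1]$,
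\begin{equation}\label{eq:convexsector}
z_+z_-\ \text{ and }\ \zeta_\gamma-\theta\ \text{ lie in the convex sector }\ \{-\pi+\eps\leq\arg\leq0\}.
\end{equation}
For $r\leq0$ they lie in the conjugate sector.

We use the fundamental domain $\{1\leq x_+/x_-<e^{2\ell_0}\}$ for $\Gamma_\gamma$. Since $\Lambda$ is acausal, $x$ accumulates in this domain only at points $[\xi]\in\Lambda$ different from $[\xi_\pm]$. At such points $\zeta(\xi,\xi_\pm)$ and $\zeta(\xi,\gamma\xi)$ are positive. Hence $x_\pm\asymp|x|$ and $\zeta(x,\gamma x)-1\asymp|x|^2$. On the fundamental domain this gives
\begin{equation}\label{eq:size}
|z_\pm|\asymp\langle y\rangle,\qquad|\zeta_\gamma-\theta|\asymp\langle y\rangle^2 .
\end{equation}

\emph{Deformation.} Fix $\theta$. For $\beta\in[0,1]$ put
\[D_\beta=1-\beta+\frac{\beta D}{2(\cosh\ell-\theta)},\qquad A_\beta=1+q(w,D_\beta w)=(1-\beta)z_+z_-+\beta\,\frac{\zeta_\gamma-\theta}{\cosh\ell-\theta}.\]
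By \eqref{eq:convexsector} and \eqref{eq:size}, $A_\beta$ avoids $(-\infty,0]$ on $\tY$, and $|A_\beta|\asymp\langle y\rangle^2$ on the fundamental domain. Let $f_\beta=\sqrt{\det D_\beta}\,A_\beta^{-s}$. Consider the $\Gamma_\gamma$-invariant holomorphic vector field $V_\beta=\frac12(D_\beta^{-1}\dot D_\beta w)\cdot\partial_w$, where the dot denotes $\partial_\beta$. It satisfies
\[V_\beta A_\beta=\partial_\beta A_\beta,\qquad\Div V_\beta=\partial_\beta\log\sqrt{\det D_\beta},\]
so that $\partial_\beta f_\beta=\Div(f_\beta V_\beta)$. By \eqref{eq:size}, $|V_\beta|=O(\langle y\rangle)$. Thus \eqref{eq:stokes} shows that $\int_{\Gamma_\gamma\backslash\tY}f_\beta\dv$ does not depend on $\beta$.

We compute it at $\beta=0$. The axis $p(\eta)=\frac12(e^\eta\xi_++e^{-\eta}\xi_-)$ lies in $\mc U$, and
\[\int_\R\zeta(z,p(\eta))^{-2s}d\eta=(z_+z_-)^{-s}\int_\R(\cosh\eta)^{-2s}d\eta .\]
This is clear for $z_\pm>0$, and follows for $\Re z_\pm>0$ by analyticity. Integrate over $\Gamma_\gamma\backslash\tY$, unfold the left side to $[0,\ell_0]\times\tY$, and apply Lemma \ref{lem:radial}. We get $\int f_0\dv=\ell_0\int_{\R^n}(1+|w|^2)^{-s}dw$. Taking $\beta=1$ and rescaling $w$ yields
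\begin{equation}\label{eq:abel}
\int_{\Gamma_\gamma\backslash\tY}f(\zeta_\gamma)\dv=\frac{\ell_0}{\sqrt{\det D}}\int_{\R^n}f\big(\cosh\ell+\tfrac12|w|^2\big)\,dw
\end{equation}
for $f(\zeta)=(\zeta-\theta)^{-s}$. Comparing with \eqref{eq:Gs} gives Euler's formula
\[G_s(\zeta)=c(s)\int_{-1}^1(\zeta-\theta)^{-s}(1-\theta^2)^{s-(n+1)/2}d\theta,\]
so \eqref{eq:abel} holds for $f=G_s$ too. The integral on its right side is then the integral of the Green function of $\HH^{n+1}$ over a horosphere, which equals $e^{-(s-n/2)\ell}/(2s-n)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:trace}]
For $x$ in a compact set and $\gamma\neq1$, Proposition \ref{prop:sector} and Lemma \ref{lem:growth} give $|\zeta(y,\gamma y)-1|\asymp\rho^{-2}\|\gamma\|$. So $\Theta_s$ is holomorphic near $\Omega\cup\tY$ in $\AdS^\C$. Moreover the sum and the integral in $\int_Y\Theta_s\dv$ converge absolutely for $\Re s>\max(n/2,\delta_\Gamma)$. For large real $s$, group the terms by conjugacy class, unfold, and apply Proposition \ref{prop:orbital}. The resulting Dirichlet series has positive coefficients. By Landau's theorem it converges in the whole half-plane, and the identity holds there.
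\end{proof}

\subsection{The spectral side}
For $u\in C^\infty(\bY)$, the integral
\[\int_Y\rho^\alpha u\dv=\int_{\bY}(1-\tau^2)^{(\alpha-n)/2-1}\,uj\,d\tau\,dv_h\]
continues meromorphically in $\alpha$, with poles in $n-2\N_0$. Let $\alpha$ be outside this set, and let $v$ be a finite sum of functions $\rho^\alpha(\log\rho)^ku$. We define the finite part $\FP\int_Yv\dv$ as the value at $\beta=0$ of the continuation of $\int_Y\rho^\beta v\dv$. By Proposition \ref{prop:mero}, $\Theta_s(y)=\rho^{2s}H_s(y,y)$. Therefore $(2s-n)\FP\int_Y\Theta_s\dv$ continues \eqref{eq:trace} meromorphically to $\C$.

\begin{prop}\label{prop:divisor}
At $s_0\notin n/2-\N_0$ this function has at most a simple pole. Its residue is the multiplicity of $s_0$ as a pole of $R_Y$, which is positive whenever $s_0$ is a pole.
\end{prop}
\begin{proof}
By Proposition \ref{prop:mero} and \eqref{eq:GPhi}, $R_Y(s)$ maps $C_c^\infty(Y)$ into $\rho^sC^\infty(\bY)$. Let $\circ$ denote the composition of kernels in which the middle integral is a finite part. The resolvent identity
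\[R_Y(s)-R_Y(s')=(\mu(s')-\mu(s))\,R_Y(s)\circ R_Y(s')\]
holds for large $s,s'$. By continuation it holds for $s,s'$ near $s_0$, where $\mu$ is a local coordinate. For $k\geq0$, define the finite rank kernels
\[\Pi_k=\frac1{2\pi i}\oint(\mu(s)-\mu(s_0))^kR_Y(s)\,d\mu(s).\]
Integrating the resolvent identity over two concentric circles gives $\Pi_k\circ\Pi_l=\Pi_{k+l}$. Thus $\Pi_0$ is a projection, and it is non-zero if $s_0$ is a pole. For $k\geq1$, $\Pi_k$ is nilpotent. The trace $\FP\int\Pi_k(y,y)\dv$ is therefore the rank of $\Pi_0$ if $k=0$, and zero otherwise.

Since $\Theta_s$ is the restriction of $R_Y(s)-G_s(\zeta)$ to the diagonal, this proves the claim when $G_s$ is regular at $s_0$. Otherwise $n$ is odd, and the polar part of $G_s$ is constant on the diagonal. It contributes a multiple of $\FP\int_Y\dv$. By \eqref{eq:gb}, this is a combination of the values at $\beta=0$ of
\[\int_\R(\cosh r)^{-\beta}e^{mr}dr=2^{\beta-1}\,\Gamma\big(\tfrac{\beta+m}2\big)\Gamma\big(\tfrac{\beta-m}2\big)\big/\,\Gamma(\beta)\]
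with $m$ odd. All these values are zero.
\end{proof}

\section{Resolvent of the wave operator}\label{sec:lorentz}

We now pass from $Y$ to $M$. The two resolvents are restrictions of one holomorphic kernel, and we compare them through their Cauchy data on $\Sigma$.

\subsection{Calder\'on projectors}
Let $\mc H=H^{1/2}(\Sigma)\oplus H^{-1/2}(\Sigma)$. In accordance with $\partial_t=i\partial_r$, the one-sided Cauchy data of a function on $Y$ are $\varrho_\pm u=(u,i\partial_ru)|_{r=\pm0}$. For $f=(f_0,f_1)\in\mc H$, define $\sigma f\in H^{-2}_{\rm comp}(Y)$ by
\[\langle\sigma f,\psi\rangle=\int_\Sigma(f_0\,\partial_r\psi+if_1\psi)\,dv_h .\]
Suppose that $u$ solves $P_su=0$ in $Y^\pm$ and is smooth up to $\Sigma$ from each side. Green's formula gives
\begin{equation}\label{eq:jump}
P_su=\sigma(\varrho_+u-\varrho_-u).
\end{equation}
The Calder\'on projectors are $\pi^\pm(s)=\pm\varrho_\pm R_Y(s)\sigma$. We use the following classical facts about elliptic differential operators \cite[\S20.1]{Ho}. For smooth $f$, the potential $R_Y(s)\sigma f$ is smooth up to $\Sigma$ from each side. The $(k,l)$ entry of $\pi^\pm(s)$ is a pseudodifferential operator of order $k-l$, so $\pi^\pm(s)$ is bounded on $\mc H$.

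\begin{lemma}\label{lem:calderon}
The operators $\pi^\pm(s)$ are complementary projections on $\mc H$, finitely meromorphic in $s\in\C$. The differences $\pi^\pm(s)-\pi^\pm(s_*)$ are compact.
\end{lemma}
\begin{proof}
By symmetry and duality, $R_Y(s):H^{-2}_{\rm comp}\to L^2_{\rm loc}$ is finitely meromorphic. We have $P_{s_*}(R_Y(s)-R_Y(s_*))=(\mu(s_*)-\mu(s))R_Y(s)$. So the difference $R_Y(s)-R_Y(s_*)$ is finitely meromorphic from $H^{-2}_{\rm comp}$ to $H^2_{\rm loc}$. Taking traces, $\pi^\pm(s)-\pi^\pm(s_*)$ is finitely meromorphic from $\mc H$ to $H^{3/2}\oplus H^{1/2}$.

By \eqref{eq:jump}, $\pi^++\pi^-=1$. Let $\Re s$ be large, and let $u$ be an $L^2$ solution in $Y^+$ that is smooth up to $\Sigma$. By \eqref{eq:jump} and uniqueness in $L^2$, its extension by zero equals $R_Y(s)\sigma\varrho_+u$. So $\pi^+\varrho_+u=\varrho_+u$. Taking $u=R_Y(s)\sigma f|_{Y^+}$ gives $(\pi^+)^2=\pi^+$, and this identity continues to all $s$.
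\end{proof}

\subsection{Boundary values}
For the Cauchy problem and the operators $E_\ret,E_\adv,U_s$ we refer to \cite{BGP,Ge}; they are entire in $s$. Let $u$ be a smooth solution of $(\Box_g+\mu(s))u=0$ on $M$ or on $\Omega$. For $\psi\in C_c^\infty$ and $f=\varrho E\psi$, Green's formula reads
\begin{equation}\label{eq:green}
\int u\psi\,dv_g=\int_{t=0}(uf_1-f_0\,\partial_tu)\,dv_h .
\end{equation}

Let $\mc T^\pm\subset\AdS^\C$ be the open set of points $z=p\cosh\eps-iT\sinh\eps$, where $p\in\Omega$, $T$ is a future unit timelike vector at $p$, and $\pm\eps>0$. It contains the lift of $Y^\pm$. For $x'\in\Omega$,
\[\zeta(z,x')=\alpha\cosh\eps-i\beta\sinh\eps,\qquad\alpha=\zeta(p,x')>-1,\quad\beta=\zeta(T,x').\]
The form $q$ is positive definite on $\{p,T\}^\perp$, so $\alpha^2+\beta^2\geq1$. Consequently
\begin{equation}\label{eq:tube}
\zeta(z,x')\notin(-\infty,1],\qquad|\zeta(z,x')\pm1|\geq\cosh\eps-1 .
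\end{equation}
Let $\Re s>0$ and $\psi\in C_c^\infty(\Omega)$. By \eqref{eq:tube}, the function
\[v_\psi(z)=\int_\Omega G_s(\zeta(z,x'))\psi(x')\,dv_g(x')\]
is holomorphic on $\mc T^\pm$. It is $O(|\eps|^{1-n})$ as $\eps\to0$, locally uniformly in $(p,T)$. For a Killing field $V$ we have $Vv_\psi=v_{V\psi}$, so all holomorphic derivatives of $v_\psi$ obey the same bound. Integrating repeatedly in $\eps$, we see that $v_\psi$ is smooth in $(\eps,p,T)$ up to $\eps=\pm0$. The limits do not depend on $T$, because $\partial_Tv_\psi=O(\eps)$. They define continuous operators $W^\pm:C_c^\infty(\Omega)\to C^\infty(\Omega)$, whose kernels are bisolutions.

For $\Re s>\delta_\Gamma$ put $W^\pm_\Gamma(s;x,x')=\sum_\gamma W^\pm(x,\gamma x')$. By Lemma \ref{lem:growth}, on a compact set all but finitely many terms are smooth, and their sum converges in $C^\infty$.

\begin{prop}\label{prop:link}
The kernel $F_s=E_\adv+iW^+$ is the unique fundamental solution of $\Box_g+\mu(s)$ on $\Omega$ that equals $iG_s(\zeta+i0)$ off the diagonal. For $\Re s>\delta_\Gamma$,
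\begin{equation}\label{eq:W}
iW^\pm_\Gamma(s)=\pm U_s\,\pi^\pm(s)\,\varrho E .
\end{equation}
\end{prop}
\begin{proof}
Let $\psi\in C_c^\infty(\Omega)$ and $f=\varrho E\psi\in C_c^\infty(S;\C^2)$. For $y\in\tY\setminus S$, the function $G_s(\zeta(y,\cdot))$ is a smooth solution on $\Omega$ by \eqref{eq:tube}. Then \eqref{eq:green} gives
\[iv_\psi(y)=\int_S\big(f_0\,\partial_{r'}+if_1\big)G_s(\zeta(y,y'))\big|_{r'=0}\,dv_h(x').\]
Thus $iv_\psi|_{\tY}$ is the potential of $\sigma f$ on $\tY$. Since $v_\psi$ is smooth up to $\Omega$, the Cauchy--Riemann equations give $\varrho_\pm v_\psi=\varrho W^\pm\psi$. Summing over $\Gamma$ and using \eqref{eq:RY}, we obtain \eqref{eq:W}. Without summing, \eqref{eq:jump} on $\tY$ gives $i(W^+-W^-)=E$ on $\Omega$. Therefore
\[F_s=E_\adv+iW^+=E_\ret+iW^- .\]

Where $x\notin J^-(x')$ we have $F_s=iW^+$. If $x\in J^+(x')\setminus\{x'\}$, then $\beta<0$, so $\zeta(z,x')$ approaches the real axis from above as $z\to x$ in $\mc T^+$. If $x$ and $x'$ are not causally related, then $\zeta>1$. So $F_s=iG_s(\zeta+i0)$ where $x\notin J^-(x')$. Where $x\notin J^+(x')$ we argue in the same way with $W^-$. Finally, the difference of two such fundamental solutions maps test functions to compactly supported solutions, and so it vanishes.
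\end{proof}

\begin{proof}[End of the proofs of Theorems \ref{thm:wick} and \ref{thm:trace}]
Summing $F_s=E_\adv+iW^+$ over $\Gamma$ and using \eqref{eq:W} gives \eqref{eq:main}. Part (2) of Theorem \ref{thm:wick} then follows from Lemma \ref{lem:calderon}.

Let $A(s)$ and $A'(s)$ be the polar parts at $s_0$ of the kernels of $R_Y$ and $-iR_\Box$. The polar part of $\pi^+$ is $\varrho_+A\sigma$. By \eqref{eq:main} and \eqref{eq:green}, $A'$ is the polar part of $(U_s\varrho_+\otimes U_s\varrho_+)A$. So $A$ and $A'$ are smooth and have the same Cauchy data on $\Sigma\times\Sigma$. Each of them solves its equation in both variables, modulo terms holomorphic at $s_0$. Hence their coefficients are finite sums of products of functions annihilated by a power of $P_{s_0}$, respectively of $\Box_g+\mu(s_0)$.

The operator $P_{s_0}$ is elliptic with analytic coefficients. So $A$ is real analytic, and it continues to small real $t=-ir$ and $t'=-ir'$. The continuation solves the same equations as $A'$ and has the same data. By uniqueness for the Cauchy problem, and descending induction on the order of the pole, it equals $A'$ near $\Sigma\times\Sigma$. Restriction to a neighbourhood of $\Sigma$ is injective on the functions involved: on $Y$ by analyticity, and on $M$ by uniqueness for the Cauchy problem. Hence corresponding linear combinations of the coefficients of $A$ and $A'$ have equal ranks. This proves part (3). Together with Proposition \ref{prop:divisor}, it completes the proof of Theorem \ref{thm:trace}.
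\end{proof}

\section{The vacuum state}\label{sec:state}

For large mass, positivity comes from reflection in $\Sigma$, as in \cite{GW}. We then show that it cannot be lost before $s$ reaches a pole. The charge form
\[\qq(f,f')=i\int_\Sigma(\bar f_0f_1'-\bar f_1f_0')\,dv_h\]
is Hermitian, and it is represented by a bounded invertible operator on $\mc H$. Put $J(s)=\pi^+(s)-\pi^-(s)$, so that $J(s)^2=1$.

\begin{prop}\label{prop:pos}
For real $s>\delta_\Gamma$, the ranges of $\pi^+(s)$ and $\pi^-(s)$ are $\qq$-orthogonal, and $\qq(f,J(s)f)\geq c_s\|f\|_{\mc H}^2$ with $c_s>0$.
\end{prop}
\begin{proof}
First let $s$ be large. Let $u_\pm$ be $L^2$ solutions in $Y^\pm$ that are smooth up to $\Sigma$. By \eqref{eq:gb}, the reflection $r\mapsto-r$ sends $\gb$ to its complex conjugate. So $\overline{u_-(-r,x)}$ is a solution in $Y^+$. The bilinear Green formula for this function and $u_+$ gives
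\[\qq(\varrho_-u_-,\varrho_+u_+)=-\int_\Sigma\big(\overline{u_-}\,\partial_ru_++u_+\,\overline{\partial_ru_-}\big)\,dv_h=0 .\]
Moreover $\pm\qq(\varrho_\pm u_\pm,\varrho_\pm u_\pm)=\mp2\Re\int_\Sigma\overline{u_\pm}\,\partial_ru_\pm\,dv_h\geq0$ by Lemma \ref{lem:coercive}. So for large $s$ the two ranges are orthogonal, and $\qq(f,J(s)f)\geq0$.

The function $\qq(\pi^-(\bar s)f,\pi^+(s)f')$ is holomorphic in $\Re s>\delta_\Gamma$, hence it vanishes there. For real $s>\delta_\Gamma$, the form $\qq(\cdot,J(s)\cdot)$ is therefore Hermitian. It is represented by a bounded self-adjoint operator, which is norm continuous in $s$. This operator is invertible because $J(s)^2=1$. Its spectrum is positive for large $s$ and never contains $0$, so it is positive for all $s>\delta_\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:state}]
Let $\psi\in C_c^\infty(M)$ and $f=\varrho E\psi$. By \eqref{eq:W}, \eqref{eq:green} and Proposition \ref{prop:pos},
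\[\int_M\bar\psi\,W^\pm_\Gamma\psi\,dv_g=\pm\qq(f,\pi^\pm f)=\qq(\pi^\pm f,J\pi^\pm f)\geq0 .\]
By construction $W_\Gamma^-=\overline{W_\Gamma^+}$, and $W^+_\Gamma-W^-_\Gamma=-iE$. So $W^+_\Gamma$ is the two-point function of a quasi-free state. Such a state is pure if and only if
\[\qq(f,Jf)=\sup_{f'\neq0}\frac{|\qq(f,f')|^2}{\qq(f',Jf')}\]
for all smooth $f$, the supremum being over smooth $f'$; see \cite[\S2]{GW}. The Cauchy--Schwarz inequality for $\qq(\cdot,J\cdot)$ bounds the quotient by $\qq(f,Jf)$, and equality holds at $f'=Jf$.

The Hadamard condition says that at each point of the wavefront set of $W_\Gamma^+$, the covectors $\xi,\xi'$ in the two variables are non-zero and null, with $\xi$ negative and $\xi'$ positive on future timelike vectors \cite{Ra,Ge}. It suffices to check this for $W^+$. As $W^+$ is a bisolution, $\xi$ and $\xi'$ are null or zero. Invariance under Killing fields $V$ gives $\xi(V)+\xi'(V)=0$, so neither of them is zero. Let $V_0$ be the future timelike Killing field that rotates the $(x_1,x_2)$-plane. For small $\theta$ with $\Im\theta<0$, the point $e^{\theta V_0}x$ lies in $\mc T^+$. By \eqref{eq:tube}, $W^+$ is thus the boundary value from the lower half-plane of a function that is holomorphic in the flow parameter of $V_0$ and bounded by a power of $|\Im\theta|^{-1}$. Hence $\xi(V_0)\leq0$ on its wavefront set, which gives the required signs.
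\end{proof}

\section{Spacetimes with quasi-Fuchsian ends}\label{sec:var}

In variable curvature there is no sum over a group, and the metric need not be analytic. Only the projectors of the two ends are available, and positivity lets us combine them.

\begin{proof}[Proof of Theorem \ref{thm:var}]
Fix a smooth spacelike Cauchy hypersurface of $X$, and let $\mc H,\qq,\varrho,U_s,E$ now refer to it. The Cauchy evolution between two compact spacelike Cauchy hypersurfaces is an isomorphism of the spaces $H^{1/2}\oplus H^{-1/2}$. It is entire in $s$, and it preserves $\qq$ when $s$ is real. By Duhamel's formula, the difference of its values at two points $s$ gains one derivative, so it is compact.

Transport the Calder\'on projectors of $M_\inn$ and $M_\out$ to the ends, and from there to $\mc H$. We get pairs of complementary projections $\pi^\pm_\inn(s)$ and $\pi^\pm_\out(s)$, with involutions $J_\inn(s)$ and $J_\out(s)$. They satisfy the conclusions of Lemma \ref{lem:calderon} and Proposition \ref{prop:pos}. Put
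\[L(s)=\pi^+_\out(s)-\pi^-_\inn(s)=\tfrac12\big(J_\inn(s)+J_\out(s)\big).\]
If $s_*$ is real and larger than both critical exponents, then $\qq(f,L(s_*)f)\geq c\|f\|^2$, so $L(s_*)$ is invertible. The difference $L(s)-L(s_*)$ is compact and finitely meromorphic. By the meromorphic Fredholm theorem, $L(s)^{-1}$ is finitely meromorphic on $\C$. Since $1=\pi^+_\out L^{-1}-\pi^-_\inn L^{-1}$, we can define
\begin{equation}\label{eq:RX}
R_X(s):=E_\adv+U_s\,\pi^+_\out L^{-1}\varrho E=E_\ret+U_s\,\pi^-_\inn L^{-1}\varrho E .
\end{equation}
This family is finitely meromorphic and satisfies both frequency conditions. The difference of two functions satisfying them is a solution whose data $f$ lie in the ranges of both $\pi^+_\out$ and $\pi^-_\inn$. Then $Lf=0$, which proves uniqueness. If $X=M$, then $L=J$ and $\pi^+L^{-1}=\pi^+$, so \eqref{eq:RX} reduces to \eqref{eq:main}.

Finally let $s=s_*$. By Theorem \ref{thm:state} and propagation of singularities, $-iU_s\pi^+_\inn\varrho E$ and $-iU_s\pi^+_\out\varrho E$ are Hadamard two-point functions on $X$. By Radzikowski's theorem \cite{Ra} they differ by a smooth kernel, and $E_\adv+U_s\pi^+_\out\varrho E$ is a Feynman inverse. So $\kappa=\pi^+_\inn-\pi^+_\out$ has a smooth kernel. Writing $J=J_\out$, we have $L=J+\kappa$ and
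\[L^{-1}=J-J\kappa J+J\kappa L^{-1}\kappa J .\]
The operator $J$ and its transpose preserve smooth data, so $\pi^+_\out L^{-1}-\pi^+_\out$ has a smooth kernel. Hence $R_X(s_*)$ differs from a Feynman inverse by a smooth bisolution, and it is a Feynman inverse itself.
\end{proof}

\end{document}
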